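\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{\underline{rank}}
\DeclareMathOperator{\replf}{rep_{l.f.}}
\DeclareMathOperator{\gr}{Gr}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
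\newcommand{\cU}{\mathcal U}
\newcommand{\tB}{\widetilde B}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\br}{\mathbf r}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}

\title[Caldero--Chapoton functions and generic bases]{Caldero--Chapoton functions and generic bases of acyclic skew-symmetrizable cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For Cartan matrices of affine type, Mou and Su proved that the locally free Caldero--Chapoton functions of Geiss, Leclerc and Schr\"oer compute the cluster variables. They also proved that, with full-rank coefficients, the generic such functions form a basis containing the cluster monomials. We give a short proof of both theorems, valid for every symmetrizable Cartan matrix with an acyclic orientation. It rests on a torus action at a single vertex and on an elementary lemma about the monomials of an element of the upper bound.
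\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $C$ be a symmetrizable generalized Cartan matrix of size $n$, with a symmetrizer $D$ and an acyclic orientation $\Omega$. These data determine a skew-symmetrizable matrix $B=(b_{ij})$, hence a cluster algebra $\cA(B)$ \cite{FZ1}. They also determine the algebra $H=H_\CC(C,D,\Omega)$ of Geiss, Leclerc and Schr\"oer \cite{GLS17}. The real Schur roots $\beta$ label both the non-initial cluster variables $X_\beta$, as $\bd$-vectors, and the indecomposable rigid locally free $H$-modules $M(\beta)$, as rank vectors.

The first theorem computes $X_\beta$ from $M(\beta)$. Here $\gr^H_\be(M)$ is the variety of locally free submodules of $M$ of rank $\be$, $\chi$ is the Euler characteristic, and $[a]_+=\max(a,0)$.

\begin{theorem}[Theorem~\ref{thm:cc}]\label{thm:intro-cc}
Let $(C,D,\Omega)$ be of arbitrary type. For each real Schur root $\beta=(d_i)_i$, the cluster variable of $\cA(B)$ with $\bd$-vector $\beta$ is
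\begin{equation}\label{eq:cc-intro}
X_\beta=\prod_{i=1}^n x_i^{-d_i}\cdot\sum_{\be\in\NN^n}\chi\bigl(\gr^H_\be(M(\beta))\bigr)\prod_{i=1}^n x_i^{\sum_j([-b_{ij}]_+d_j+b_{ij}e_j)}.
\end{equation}
The corresponding formula with principal coefficients also holds.
\end{theorem}

For quivers this is due to Caldero--Chapoton \cite{CC} and Caldero--Keller \cite{CK}. Geiss, Leclerc and Schr\"oer \cite{GLS18} introduced the locally free version and established it in finite type. Mou \cite{Mou} treated rank two, Labardini-Fragoso and Mou \cite{LM} treated type $\widetilde C_n$ with minimal symmetrizer, and Mou and Su \cite[Theorem 1.1]{MS} treated all affine types.

The second theorem concerns bases. Let $\tB$ be an $m\times n$ integer matrix whose first $n$ rows form $B$. Each $\bh\in\ZZ^m$ determines a rank vector, and a general locally free module of that rank gives a Laurent polynomial $X^{\tB}_\bh$ (Definition~\ref{def:generic}).

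\begin{theorem}[Theorem~\ref{thm:basis}]\label{thm:intro-basis}
Let $(C,D,\Omega)$ be of arbitrary type and let $\tB$ have rank $n$. Then the functions $X^{\tB}_\bh$, $\bh\in\ZZ^m$, form a $\ZZ$-basis of $\cA(\tB)$, and every cluster monomial is one of them.
\end{theorem}

The affine case is \cite[Theorem 1.2]{MS}. Generic bases for quivers were developed in \cite{Du,DXX,GLS12,Pl,Qin}. Fei \cite{Fei} has recently constructed bases for a class of skew-symmetrizable cluster algebras containing the acyclic ones. His functions are defined differently, by monodromy traces over $\CC(\!(t)\!)$, and his proof uses mutations of species with potentials and Qin's basis criterion \cite{Qin}.

Mou and Su transport the Caldero--Chapoton (CC) functions along reflection functors by the recurrence of \cite{Mou}. They reach all real Schur roots through the classification of Coxeter orbits in affine root systems and the theorem in finite type. They obtain the basis from Qin's criterion, with a separate argument in type $\widetilde A$. None of these tools is needed here. We keep the orientation fixed and use two observations.
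\begin{enumerate}
\item The CC function of \emph{every} locally free module lies in the upper bound, that is, it remains a Laurent polynomial after any one mutation (Proposition~\ref{prop:upper}). This only requires a divisibility by a power of $1+y_k$, which a torus action provides at every vertex $k$.
\item From the lowest monomial of an element of the upper bound, one can climb in the directions $1,\dots,n$ in turn and reach a monomial that is sufficiently high (Lemma~\ref{lem:climb}).
\end{enumerate}
By (2), the process of subtracting CC functions to cancel lowest terms terminates, which gives the basis. Also by (2), an element of the upper bound is determined by its lowest term once its exponents satisfy two linear inequalities (Proposition~\ref{prop:unique}). Rigidity implies these inequalities, and \eqref{eq:cc-intro} follows.

We quote the Laurent phenomenon and the separation formula \cite{FZ1,FZ4}, basic facts on locally free and rigid modules (Proposition~\ref{prop:euler} and Theorem~\ref{thm:rigid}), and Rupel's description of clusters by species over finite fields (Theorem~\ref{thm:rupel}). All of these are also inputs to \cite{MS}, and none of them involves the varieties $\gr^H_\be(M)$. Rupel's theorem already underlies the labelling $\beta\mapsto X_\beta$. Beyond that, we use it to know the lowest term of a cluster monomial, to bound its other exponents, and to know that its $\bd$-vector comes from a rigid module.

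Section~\ref{sec:H} recalls the algebra $H$ and proves the two inequalities. Section~\ref{sec:cluster} studies the upper bound. Theorem~\ref{thm:intro-cc} is proved in Section~\ref{sec:cc} and Theorem~\ref{thm:intro-basis} in Section~\ref{sec:bases}.

\section{\texorpdfstring{Representations of $H(C,D,\Omega)$}{Representations of H(C,D,Omega)}}\label{sec:H}

\subsection{The algebra and its locally free modules}

Write $I=\{1,\dots,n\}$, $C=(c_{ij})$ and $D=\operatorname{diag}(c_i)$, where the $c_i$ are positive integers and $DC$ is symmetric. As $\Omega$ is acyclic, we may number the vertices so that $\Omega=\{(i,j)\mid i<j,\ c_{ij}<0\}$. The pair $(i,j)$ is drawn as an arrow $j\to i$. The matrix $B$ has zero diagonal and
\[
b_{ij}=|c_{ij}|\quad(i<j),\qquad b_{ij}=-|c_{ij}|\quad(i>j),
\]
so $DB$ is skew-symmetric.

Put $H_i=\CC[\varepsilon_i]/(\varepsilon_i^{c_i})$. For $(i,j)\in\Omega$ and $\gamma_{ij}=\gcd(|c_{ij}|,|c_{ji}|)$, the bimodule
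\[
{}_iH_j=\Bigl((H_i\otimes_\CC H_j)\big/\bigl(\varepsilon_i^{|c_{ji}|/\gamma_{ij}}\otimes1-1\otimes\varepsilon_j^{|c_{ij}|/\gamma_{ij}}\bigr)\Bigr)^{\oplus\gamma_{ij}}
\]
is free of rank $|c_{ij}|$ over $H_i$ and free of rank $|c_{ji}|$ over $H_j$. The tensor algebra of $\bigoplus_\Omega{}_iH_j$ over $\prod_iH_i$ is $H$. Thus a (finite-dimensional) $H$-module $M$ consists of $H_i$-modules $M_i$ and $H_i$-linear maps $M_{ij}\colon{}_iH_j\otimes_{H_j}M_j\to M_i$ for $(i,j)\in\Omega$.

One calls $M$ \emph{rigid} if $\Ext^1_H(M,M)=0$, and \emph{locally free} if each $M_i$ is free. In the latter case the ranks of the $M_i$ form the vector $\rank M\in\NN^n$. Since $H_i$ is local and self-injective, the quotient of a locally free module by a locally free submodule is locally free.

Inequalities between vectors and the operation $[-]_+$ are understood coordinatewise. Define a bilinear form on $\ZZ^n$ and a map $\bg\colon\ZZ^n\to\ZZ^n$ by
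\begin{equation}\label{eq:g}
\langle\ba,\be\rangle=\sum_kc_ka_k\Bigl(e_k-\sum_{j<k}|b_{kj}|e_j\Bigr),\qquad
\bg(\bv)_k=-v_k+\sum_{j<k}|b_{kj}|\,[v_j]_+ .
\end{equation}
The map $\bg$ is bijective, because one can solve for $v_1,\dots,v_n$ successively. From the definitions and the skew-symmetry of $DB$,
\begin{equation}\label{eq:pairing}
\ba^TD\,\bg(\be)=-\langle\ba,\be\rangle,\qquad \ba^TDB\,\be=\langle\ba,\be\rangle-\langle\be,\ba\rangle\qquad(\ba,\be\in\NN^n).
\end{equation}

\begin{proposition}[{\cite[Propositions 3.5 and 4.1]{GLS17}}]\label{prop:euler}
Locally free $H$-modules $M,N$ have projective dimension at most one, and $\dim\Hom_H(M,N)-\dim\Ext^1_H(M,N)=\langle\rank M,\rank N\rangle$.
\end{proposition}

\subsection{Rigid modules}

For a prime power $q$, let $\Lambda_q$ be the species of type $(C,D,\Omega)$ over $\mathbb F_q$. It is defined like $H$, with $\mathbb F_{q^{c_i}}$ in place of $H_i$ and $\gamma_{ij}$ copies of $\mathbb F_{q^{\operatorname{lcm}(c_i,c_j)}}$ in place of ${}_iH_j$. This algebra is hereditary, and its Euler form on dimension vectors is again $\langle-,-\rangle$.

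For $\bd\in\NN^n$ set
\[
\cE(\bd)=\{0\}\cup\{\be\in\NN^n\mid\langle\be,\bd\rangle>0\ \text{ and }\ \langle\bd,\bd-\be\rangle\ge0\}.
\]
The next lemma is a standard vanishing argument; compare \cite{CR}.

\begin{lemma}\label{lem:ineq}
If $M$ is a rigid locally free $H$-module of rank $\bd$, then the rank vector of every locally free submodule lies in $\cE(\bd)$. The same holds for the dimension vectors of the submodules of a rigid $\Lambda_q$-module of dimension vector $\bd$.
\end{lemma}

\begin{proof}
Let $N\ne0$ be such a submodule, with vector $\be$. In both cases $\Ext^2(M/N,M)=\Ext^2(M,N)=0$. So $\Ext^1(N,M)$ and $\Ext^1(M,M/N)$ are quotients of $\Ext^1(M,M)=0$. Hence $\langle\be,\bd\rangle=\dim\Hom(N,M)>0$ and $\langle\bd,\bd-\be\rangle=\dim\Hom(M,M/N)\ge0$.
\end{proof}

The \emph{real Schur roots} are the dimension vectors $\beta$ of the indecomposable rigid $\Lambda_q$-modules. They do not depend on $q$ \cite[Corollary 4.8]{HK}, and $\beta$ determines the module $V_q(\beta)$ up to isomorphism.

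\begin{theorem}[{\cite[Theorems 1.1 and 1.2(a)]{GLS20}}]\label{thm:rigid}
Taking rank vectors is a bijection from the isomorphism classes of indecomposable rigid locally free $H$-modules to the real Schur roots. Moreover, the dimension vector of any rigid $\Lambda_q$-module is the rank vector of a rigid locally free $H$-module.
\end{theorem}

In \cite{GLS20} the second statement is given for a species $\widetilde H$ of the same type over $\CC(\!(\epsilon)\!)$. The change of field is harmless, for the following standard reason. The distinct indecomposable summands of a rigid $\Lambda_q$-module can be ordered into an exceptional sequence \cite[Section 4]{HR}, and their dimension vectors satisfy $\langle\beta_i,\beta_j\rangle\ge0$. By \cite[Section 4]{HK}, $\widetilde H$ has an exceptional sequence $(W_i)$ with the same dimension vectors. In an exceptional sequence at most one of $\Hom(W_i,W_j)$ and $\Ext^1(W_i,W_j)$ is nonzero, since a nonzero map $W_i\to W_j$ is injective or surjective \cite[Lemma 4.1]{HR}. So all the groups $\Ext^1(W_i,W_j)$ vanish.

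\section{Cluster algebras}\label{sec:cluster}

\subsection{Cluster variables}

Let $\tB$ be an $m\times n$ integer matrix extending $B$, with columns $\bb_1,\dots,\bb_n$. The first $n$ coordinates of a vector in $\ZZ^m$ form its \emph{principal part}. Put $\hat y_k=x^{\bb_k}$, so that $\hat y^\be=x^{\tB\be}$. Mutation of the initial seed in direction $k$ replaces $x_k$ by
\begin{equation}\label{eq:exchange}
x_k'=x_k^{-1}x^{[-\bb_k]_+}(1+\hat y_k).
\end{equation}
Iterated mutations produce the clusters, each consisting of $n$ cluster variables \cite{FZ1}. The cluster variables generate $\cA(\tB)$ as an algebra over $\ZZ[x_{n+1}^{\pm1},\dots,x_m^{\pm1}]$. The monomials in the variables of a single cluster are the \emph{cluster monomials}.

We write $\cA_\bullet(B)$ in the case of \emph{principal coefficients}, where $m=2n$ and the lower half of $\tB$ is the identity matrix. Each cluster monomial of $\cA_\bullet(B)$ has the form $x^\ba F(\hat y)$ for a unique $\ba\in\ZZ^n$ and a unique polynomial $F$. By the \emph{separation formula} \cite[Corollary 6.3]{FZ4}, the corresponding cluster monomial of any $\cA(\tB)$ is $x^\bh F(\hat y)$ for some $\bh\in\ZZ^m$ with principal part $\ba$. The $\bd$-vector of a cluster variable records the exponents of $x_1,\dots,x_n$ in its denominator. It does not depend on the coefficients \cite[Section 7]{FZ4}.

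\begin{theorem}[Rupel \cite{Ru}; see also \cite{RS}]\label{thm:rupel}
Taking $\bd$-vectors is a bijection $X_\beta\mapsto\beta$ from the non-initial cluster variables of $\cA_\bullet(B)$ to the real Schur roots. Furthermore:
\begin{enumerate}
\item There are polynomials $P_{\beta,\be}$ such that, for all prime powers $q$, the module $V_q(\beta)$ has $P_{\beta,\be}(q)$ submodules of dimension vector $\be$. One has $X_\beta=x^{\bg(\beta)}\sum_\be P_{\beta,\be}(1)\,\hat y^\be$.
\item If $X_{\beta_1},\dots,X_{\beta_s}$ lie in one cluster, then $\bigoplus_iV_q(\beta_i)$ is rigid, and it vanishes at each vertex $j$ such that $x_j$ lies in this cluster.
\end{enumerate}
\end{theorem}

Part (1) is the classical limit of \cite[Theorem 1.1 and Corollary 1.2]{Ru}, and part (2) is the correspondence between seeds and local tilting representations proved there. Rupel uses the opposite orientation; vector space duality turns his formula into the one above.

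\subsection{The upper bound}

From now on \emph{$\tB$ has rank $n$}, as it does for principal coefficients. The \emph{upper bound} \cite{BFZ} is the ring
\[
\cU=\ZZ[x_1^{\pm1},\dots,x_m^{\pm1}]\cap\bigcap_{k\in I}\ZZ[x_1^{\pm1},\dots,(x_k')^{\pm1},\dots,x_m^{\pm1}],
\]
where $x_k'$ replaces $x_k$ in the $k$-th term. The Laurent phenomenon \cite{FZ1} gives $\cA(\tB)\subseteq\cU$.

Let $\supp f\subset\ZZ^m$ be the set of exponents of a Laurent polynomial $f$. A \emph{$k$-string} of $f$ is the sum of its terms with exponents in one coset $\ba+\ZZ\bb_k$. It has the form $x^\ba P(\hat y_k)$ with $P\in\ZZ[y^{\pm1}]$. As $b_{kk}=0$, all its terms have the same degree $a_k$ in $x_k$. The following criterion is well known; compare \cite[Section 4]{BFZ}.

\begin{lemma}\label{lem:div}
A Laurent polynomial $f\in\ZZ[x_1^{\pm1},\dots,x_m^{\pm1}]$ lies in $\cU$ if and only if $(1+y)^{[-a_k]_+}$ divides $P$ for every $k\in I$ and every $k$-string $x^\ba P(\hat y_k)$ of $f$.
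\end{lemma}

\begin{proof}
Write $f=\sum_sf_sx_k^s$ with $f_s$ independent of $x_k$. By \eqref{eq:exchange},
\[
f=\sum_sf_s\,x^{s[-\bb_k]_+}(1+\hat y_k)^s(x_k')^{-s}.
\]
This is a Laurent polynomial in the mutated variables exactly when $(1+\hat y_k)^{-s}$ divides $f_s$ for all $s<0$. Multiplication by $1+\hat y_k$ respects the cosets of $\ZZ\bb_k$, so this can be tested on each string.
\end{proof}

Extend $\bb_1,\dots,\bb_n$ to a basis $\bb_1,\dots,\bb_m$ of $\mathbb Q^m$. Say that $\ba$ is \emph{lower} than $\ba'$ if the last nonzero coordinate of $\ba'-\ba$ in this basis is positive. This is a total order on $\ZZ^m$.

Both main theorems depend on the next lemma. The use of divisibility to control supports is familiar from rank two \cite{LLZ}, and the idea of tracking a lowest and a highest term together comes from Qin's bidegrees \cite{Qin}.

\begin{lemma}\label{lem:climb}
Let $\bh$ be the lowest exponent of a nonzero $f\in\cU$. Then there is $\bt\in\NN^n$ with
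\[
\bh+\tB\bt\in\supp f\qquad\text{and}\qquad h_k\ge\bg(\bt)_k\quad\text{for all }k\in I.
\]
\end{lemma}

\begin{proof}
Suppose that $t_1,\dots,t_{k-1}$ have been chosen with $\ba=\bh+\sum_{j<k}t_j\bb_j\in\supp f$. For $s<0$ the vector $\ba+s\bb_k$ is lower than $\bh$, so it is not in $\supp f$. The $k$-string of $f$ through $\ba$ is therefore $x^\ba P(\hat y_k)$ for a nonzero \emph{polynomial} $P$. Put $t_k=\deg P$. Then $\ba+t_k\bb_k\in\supp f$, and Lemma~\ref{lem:div} gives
\begin{equation}\label{eq:climb}
t_k\ge-a_k=-h_k+\sum_{j<k}|b_{kj}|t_j .
\end{equation}
This is the inequality $h_k\ge\bg(\bt)_k$.
\end{proof}

\begin{proposition}\label{prop:unique}
Take principal coefficients and let $\bd\in\NN^n$. There is at most one polynomial $F\in\ZZ[y_1,\dots,y_n]$ with constant term $1$ and all exponents in $\cE(\bd)$ such that $x^{\bg(\bd)}F(\hat y)\in\cU$.
\end{proposition}

\begin{proof}
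Suppose that $F\ne F'$ are two such polynomials, and apply Lemma~\ref{lem:climb} to $x^{\bg(\bd)}(F-F')(\hat y)$. We obtain exponents $\be$ and $\be+\bt$ of $F-F'$, with $\bt\in\NN^n$, such that
\[
\bg(\bd)+B\be-\bg(\bt)\ge0 .
\]
The constant terms cancel, so $\be$ and $\be+\bt$ are nonzero elements of $\cE(\bd)$. Multiplying by the nonnegative row vector $\bd^TD$ and using \eqref{eq:pairing}, we get the contradiction
\[
0\le-\langle\bd,\bd\rangle+\langle\bd,\be\rangle-\langle\be,\bd\rangle+\langle\bd,\bt\rangle
=-\langle\be,\bd\rangle-\langle\bd,\bd-(\be+\bt)\rangle<0.\qedhere
\]
\end{proof}

\begin{example}
The strict inequality in the definition of $\cE(\bd)$ is essential. For the Kronecker quiver and $\bd=(2,2)$, the monomial $x^{\bg(\bd)}\hat y_1\hat y_2$ involves only frozen variables. So $F=(1+y_1+y_1y_2)^2+\lambda y_1y_2$ satisfies $x^{\bg(\bd)}F(\hat y)\in\cU$ for every $\lambda\in\ZZ$. All its exponents satisfy $\langle\be,\bd\rangle=\langle\bd,\bd-\be\rangle\ge0$, but $\langle\be,\bd\rangle=0$ for $\be=(1,1)$.
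\end{example}

\section{Caldero--Chapoton functions}\label{sec:cc}

\subsection{CC functions lie in the upper bound}

Let $M$ be locally free of rank $\br$. Its locally free submodules of rank $\be$ form a locally closed subvariety $\gr^H_\be(M)$ of a product of Grassmannians. Following \cite{GLS18,MS}, put
\[
F_M=\sum_{0\le\be\le\br}\chi(\gr^H_\be(M))\,y^\be\in\ZZ[y_1,\dots,y_n].
\]
This polynomial has constant term $1$. The \emph{CC function with principal coefficients} is $X_M^\bullet=x^{\bg(\br)}F_M(\hat y)$.

We use two standard properties of the Euler characteristic of complex varieties. First, $\chi(Z)=\chi(Z^T)$ if a torus $T$ acts on $Z$. Second, for a morphism $\pi\colon Z\to Y$ the function $z\mapsto\chi(\pi^{-1}(z))$ is constructible. If it takes the value $n_i$ on the part $Y_i$ of a finite constructible partition of $Y$, then $\chi(Z)=\sum_in_i\chi(Y_i)$; see \cite{Mac}.

\begin{lemma}\label{lem:vertex}
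Let $V$ be a free module of rank $r$ over $R=\CC[\varepsilon]/(\varepsilon^c)$, and let $\varphi\colon R^p\to V$ and $\psi\colon V\to R^{p'}$ be $R$-linear. Let $Z_e$ be the variety of free submodules $W\subseteq V$ of rank $e$ with $\im\varphi\subseteq W\subseteq\ker\psi$. Then $\sum_e\chi(Z_e)y^e$ is divisible by $(1+y)^s$, where $s=[r-p-p']_+$.
\end{lemma}

\begin{proof}
We may assume $s>0$. By the Smith normal form, $\im\varphi$ lies in the span of $p$ members $u_1,\dots,u_p$ of a basis of $V$, and $\ker\psi$ contains $r-p'$ members of another basis. Among the latter we can choose $w_1,\dots,w_s$ so that $u_1,\dots,u_p,w_1,\dots,w_s$ are linearly independent in $V/\varepsilon V$. These vectors extend to a basis of $V$. Hence
\[
V=V'\oplus Rw_1\oplus\dots\oplus Rw_s,\qquad\im\varphi\subseteq V',\qquad\psi(w_i)=0 .
\]
Let $(\CC^*)^s$ act by scaling the $w_i$ and fixing $V'$. It preserves $\im\varphi$ and $\ker\psi$, so it acts on $Z_e$. A fixed point has the form $W=W'\oplus W_1\oplus\dots\oplus W_s$ with $W'\subseteq V'$ and $W_i\subseteq Rw_i$. Such a sum is free exactly when $W'$ is free and each $W_i$ is $0$ or $Rw_i$. The condition $\im\varphi\subseteq W\subseteq\ker\psi$ involves only $W'$. So our polynomial is $(1+y)^s$ times the analogous polynomial for $V'$.
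\end{proof}

We now fibre $\gr^H_\be(M)$ by forgetting one vertex. This device is used for quivers with potentials in \cite{DWZ}, and for $H$-modules at a sink or source in \cite{Mou}, in order to compare a module with its mutation. Here no mutated module is needed.

\begin{proposition}\label{prop:upper}
Let $M$ be locally free of rank $\br$, and let $\bh\in\ZZ^m$ satisfy $h_k\ge\bg(\br)_k$ for all $k\in I$. Then $x^\bh F_M(\hat y)\in\cU$.
\end{proposition}

\begin{proof}
Fix $k\in I$. As $\tB$ has rank $n$, a nonzero $k$-string of $x^\bh F_M(\hat y)$ is obtained by fixing $0\le e_j\le r_j$ for all $j\ne k$. It equals $x^\ba P(\hat y_k)$, where
\[
\ba=\bh+\sum_{j\ne k}e_j\bb_j,\qquad P=\sum_{e_k}\chi(\gr^H_\be(M))\,y^{e_k}.
\]
Put $p=\sum_{j>k}|b_{kj}|e_j$ and $p'=\sum_{j<k}|b_{kj}|(r_j-e_j)$. The hypothesis on $\bh$ gives $-a_k\le r_k-p-p'$. By Lemma~\ref{lem:div}, it suffices to show that $(1+y)^s$ divides $P$ for $s=[r_k-p-p']_+$.

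Let $Y$ be the variety of tuples $(N_j)_{j\ne k}$ of free submodules $N_j\subseteq M_j$ of rank $e_j$ that are stable under the maps $M_{ij}$ with $i,j\ne k$. For each $e_k$, forgetting $N_k$ gives a morphism $\gr^H_\be(M)\to Y$. Its fibre over $(N_j)$ is the variety $Z_{e_k}$ of Lemma~\ref{lem:vertex} for $R=H_k$ and the maps
\[
\bigoplus_{j:\,(k,j)\in\Omega}{}_kH_j\otimes_{H_j}N_j\xrightarrow{\ \varphi\ }M_k\xrightarrow{\ \psi\ }\bigoplus_{j:\,(j,k)\in\Omega}\Hom_{H_j}({}_jH_k,M_j/N_j)
\]
induced by the $M_{kj}$ and the $M_{jk}$. The source of $\varphi$ is free of rank $p$. Since each $H_i$ is isomorphic to its $\CC$-dual, $\Hom_{H_j}({}_jH_k,H_j)\cong\Hom_\CC({}_jH_k,\CC)$ is free of rank $|c_{kj}|$ over $H_k$. As $M_j/N_j\cong H_j^{r_j-e_j}$, the target of $\psi$ is free of rank $p'$.

Thus at every point of $Y$ the polynomial $\sum_{e_k}\chi(Z_{e_k})y^{e_k}$ is divisible by $(1+y)^s$. Partition $Y$ into finitely many constructible sets $Y_i$ on which this polynomial takes a constant value $P_i$. Then $P=\sum_i\chi(Y_i)P_i$ is divisible by $(1+y)^s$ too.
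\end{proof}

\subsection{Cluster monomials as CC functions}

\begin{theorem}\label{thm:cc}
Let $X_{\beta_1},\dots,X_{\beta_s}$ be non-initial cluster variables from one cluster of $\cA_\bullet(B)$, with repetitions allowed, and let $\bd=\beta_1+\dots+\beta_s$. Then there is a rigid locally free $H$-module $M$ of rank $\bd$, and any such module satisfies
\[
X_M^\bullet=X_{\beta_1}\cdots X_{\beta_s}.
\]
In particular $X^\bullet_{M(\beta)}=X_\beta$ for every real Schur root $\beta$. Hence $M\mapsto X^\bullet_M$ is a bijection from the isomorphism classes of indecomposable rigid locally free modules to the non-initial cluster variables.
\end{theorem}

\begin{proof}
The module $V_q=\bigoplus_iV_q(\beta_i)$ is rigid by Theorem~\ref{thm:rupel}(2), so $M$ exists by Theorem~\ref{thm:rigid}. By Lemma~\ref{lem:ineq} and Proposition~\ref{prop:upper}, the polynomial $F_M$ satisfies the conditions of Proposition~\ref{prop:unique}.

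By Theorem~\ref{thm:rupel}(1), we have $X_{\beta_1}\cdots X_{\beta_s}=x^{\bg(\bd)}F(\hat y)$ for a polynomial $F$ with constant term $1$. This product lies in $\cU$ by the Laurent phenomenon. Each exponent $\be$ of $F$ is a sum $\be_1+\dots+\be_s$ with all $P_{\beta_i,\be_i}\ne0$. For large $q$ none of these polynomials vanishes at $q$, so $V_q$ has a submodule of dimension vector $\be$. Hence $\be\in\cE(\bd)$ by Lemma~\ref{lem:ineq}. Proposition~\ref{prop:unique} now gives $F=F_M$.
\end{proof}

Setting the frozen variables equal to $1$ in $X^\bullet_{M(\beta)}=X_\beta$ gives \eqref{eq:cc-intro}. This proves Theorem~\ref{thm:intro-cc}.

\section{Generic bases}\label{sec:bases}

\subsection{Generic CC functions}

The locally free modules of rank $\br$ are parametrized by the affine space
\[
\replf(H,\br)=\prod_{(i,j)\in\Omega}\Hom_{H_i}\bigl({}_iH_j\otimes_{H_j}H_j^{r_j},H_i^{r_i}\bigr).
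\]
The varieties $\gr^H_\be(M)$ are the fibres of a morphism to this space, namely the projection from the variety of pairs $(N,M)$ with $N\in\gr^H_\be(M)$. So $M\mapsto F_M$ is constructible, and it takes a constant value $F_\br$ on a dense open subset.

\begin{definition}[{\cite[Section 6]{MS}}]\label{def:generic}
For $\bh\in\ZZ^m$, let $\bv\in\ZZ^n$ be the vector such that $\bg(\bv)$ is the principal part of $\bh$, and put $\br(\bh)=[\bv]_+$. The \emph{generic CC function} of degree $\bh$ is
\[
X^{\tB}_\bh=x^\bh F_{\br(\bh)}(\hat y).
\]
\end{definition}

We shall use the following consequence of \eqref{eq:g}:
\begin{equation}\label{eq:decoration}
\bg(\bv)=\bg([\bv]_+)+[-\bv]_+ .
\end{equation}

\subsection{The basis theorem}

The basis property does not depend on the modules being generic.

\begin{proposition}\label{prop:anybasis}
For each $\bh\in\ZZ^m$ choose any locally free module $M_\bh$ of rank $\br(\bh)$. Then the elements $f_\bh=x^\bh F_{M_\bh}(\hat y)$ form a $\ZZ$-basis of $\cU$. Moreover $\cU=\cA(\tB)$.
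\end{proposition}

\begin{proof}
We have $f_\bh\in\cU$ by \eqref{eq:decoration} and Proposition~\ref{prop:upper}. The lowest term of $f_\bh$ is $x^\bh$, so these elements are linearly independent.

Write $\ba\preceq\ba'$ if $\ba'-\ba\in\tB\NN^n$. Since $\tB$ has rank $n$, this is a partial order with finite intervals. Given $f\in\cU$, let $\Sigma$ be the union of all intervals with both ends in $\supp f$. This set is finite, contains $\supp f$, and contains every interval with both ends in $\Sigma$.

Suppose $f\ne0$. Let $\lambda x^\bh$ be its lowest term, let $\br=\br(\bh)$, and take $\bt$ from Lemma~\ref{lem:climb}. By \eqref{eq:g},
\[
r_k=\Bigl[-h_k+\sum_{j<k}|b_{kj}|r_j\Bigr]_+ ,
\]
so \eqref{eq:climb} and induction on $k$ give $\br\le\bt$. Every exponent $\ba$ of $f_\bh$ therefore satisfies $\bh\preceq\ba\preceq\bh+\tB\bt$, and so lies in $\Sigma$. Thus $f-\lambda f_\bh$ is again an element of $\cU$ supported in $\Sigma$, and all its exponents are higher than $\bh$. Repeat this step with the same finite set $\Sigma$. After finitely many steps we reach $0$, so the $f_\bh$ span $\cU$.

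The equality $\cU=\cA(\tB)$ is due to \cite{BFZ}, and it also follows from what we have just proved. Choose each $M_\bh$ with all structure maps zero. The proof of Lemma~\ref{lem:vertex} with $p=p'=0$ gives $F_{M_\bh}=\prod_k(1+y_k)^{r_k}$. By \eqref{eq:exchange} and \eqref{eq:decoration}, $f_\bh$ is then $\prod_kx_k^{[-v_k]_+}(x_k')^{[v_k]_+}$ times a Laurent monomial in the frozen variables, with $\bv$ as in Definition~\ref{def:generic}. Hence $\cU\subseteq\cA(\tB)$.
\end{proof}

\begin{theorem}\label{thm:basis}
If $\tB$ has rank $n$, then $\{X^{\tB}_\bh\mid\bh\in\ZZ^m\}$ is a $\ZZ$-basis of $\cA(\tB)$ that contains every cluster monomial.
\end{theorem}

\begin{proof}
It is a basis by Proposition~\ref{prop:anybasis}, applied to general modules $M_\bh$.

Let $z$ be a cluster monomial of $\cA(\tB)$. By Theorem~\ref{thm:cc}, the corresponding cluster monomial of $\cA_\bullet(B)$ is $x^{\bu+\bg(\bd)}F_M(\hat y)$, where $x^\bu$ collects the initial variables and $M$ is rigid and locally free of rank $\bd$. The vectors $\bu,\bd\in\NN^n$ have disjoint supports by Theorem~\ref{thm:rupel}(2), so $\bu+\bg(\bd)=\bg(\bd-\bu)$ by \eqref{eq:decoration}. The separation formula gives $z=x^\bh F_M(\hat y)$ for some $\bh$ with $\br(\bh)=\bd$.

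It remains to check that $F_M=F_\bd$. The group $G=\prod_i\operatorname{GL}_{d_i}(H_i)$ acts on $\replf(H,\bd)$ by change of basis. Since $M$ is rigid, Proposition~\ref{prop:euler} gives
\[
\dim G-\dim\replf(H,\bd)=\langle\bd,\bd\rangle=\dim\Aut_H(M).
\]
So the orbit of $M$ is dense. Hence $F_M=F_\bd$ and $z=X^{\tB}_\bh$.
\end{proof}

\end{document}
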